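# The Klartag–Regev–Grupel conjecture on sampling the sphere by two orthogonal subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\subset S^{n-1}$ have measure at least $e^{-k}$, and let $H$ be a random subspace of dimension $\lfloor n/2\rfloor$. We prove that, with probability at least $1-e^{-k}$, the geometric mean of the measures of $A$ in $H$ and in $H^\perp$ is at least $1-Ck^2/n$ times the measure of $A$. The error term is optimal. The case $k=c\sqrt n$ settles a conjecture of Klartag and Regev, in the stronger form stated by Grupel. A variant determines the interactive communication complexity of estimating the squared chordal distance between a line and a $q$-plane.

## 1. Introduction

Let $\sigma$ be the uniform probability measure on $S^{n-1}$, and $\sigma_H$ the one on $S^{n-1}\cap H$. Unless stated otherwise, $H$ is uniform in the Grassmannian $\mathcal G_{n,\lfloor n/2\rfloor}$. Sets and protocols are measurable, and $c,C$ denote positive absolute constants.

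### Previous results

Klartag and Regev [KR] proved that if $\sigma(A)\ge Ce^{-cn^{1/3}}$, then $\sigma_H(A)=(1\pm0.1)\sigma(A)$ except with probability $Ce^{-cn^{1/3}}$. Caps show that the exponent $1/3$ is optimal. They suggested that the exponent becomes $1/2$ for a lower bound on the average of $\sigma_H(A)$ and $\sigma_{H^\perp}(A)$. Grupel [Gr, Conjecture 1.1] stated a stronger form.

**Conjecture.** If $\sigma(A)\ge e^{-c\sqrt n}$, then
$$\mathbb P\Big(\sqrt{\sigma_H(A)\,\sigma_{H^\perp}(A)}\ge0.9\,\sigma(A)\Big)\ge1-Ce^{-c'\sqrt n}.$$

Grupel proved this for sets that depend on at most $c\sqrt n$ directions.

The conjecture was motivated by the Vector-in-Subspace problem. Raz [Ra] solved that problem with $O(\sqrt n)$ bits of communication, and [KR] gave the lower bound $\Omega(n^{1/3})$. Wang [W] recently proved the optimal bound $\Omega(\sqrt n)$ without going through the conjecture. Wang's argument uses a cancellation that holds after averaging over a complete partition into rectangles, and that need not hold in a single rectangle.

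### New results

**Theorem 1.** For all $n\ge2$, $k\ge1$ and $A\subset S^{n-1}$ with $\sigma(A)\ge e^{-k}$,
$$\mathbb P\Big(\sqrt{\sigma_H(A)\,\sigma_{H^\perp}(A)}\ge\big(1-Ck^2/n\big)\,\sigma(A)\Big)\ge1-e^{-k}.$$

Taking $k=c\sqrt n$ proves the conjecture. The order $k^2/n$ is optimal for $C\le k\le\sqrt n$; see the remark in Section 6.

**Theorem 2.** Let $1\le q\le n/2$ and $n^{-1/2}\le\alpha\le1/10$. Alice holds $x\in S^{n-1}$ and Bob holds $H\in\mathcal G_{n,q}$. The public-coin interactive communication complexity of estimating $|P_Hx|^2$ within $\pm\alpha$, with success probability $2/3$, is
$$\Theta\big(\sqrt q/\alpha+1/\alpha^2\big).$$

This is the classical cost of estimating the outcome probability of a rank-$q$ quantum measurement. The new part is the lower bound $\sqrt q/\alpha$. The best interactive lower bounds I know to have been stated are $\Omega(\sqrt q)$, from [W], and $\Omega(1/\alpha^2)$, from Chakrabarti and Regev [CR]. Gosset and Smolin [GS] gave the upper bound up to logarithmic factors. Theorem 2 shows that their dependence on rank and accuracy is optimal, even with interaction.

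### Method

Our setting is related to that of Dai, Rider and Liu [DRL]. They compare planes of unequal dimension through the volume of chordal balls, and quantize by codewords.

Here we quantize part of a large set by a single line $\mathbb Rv$, chosen so that the residual is sub-Gaussian. To leading order, $H$ then matters only through its chordal distance to $\mathbb Rv$. This effect is an explicit volume ratio, and it cancels between $H$ and $H^\perp$, as in Grupel's special case. Only the classical case of the volume formula, a line against a $q$-plane, is needed.

The residual is controlled by a level-$d$ inequality for sub-Gaussian measures (Lemma 6). Sub-Gaussian components and their Hermite moments are also central in [W], where the estimates lose quadratically in the degree. Lemma 6 has a different proof and has no such loss. This lets us treat all degrees up to $k$ for a single set.

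## 2. The main inequality

For $1\le r\le\dim H^\perp$, define $\sigma_{H,r}$ as follows. Choose a uniform $r$-dimensional subspace $L\subset H^\perp$, and then a uniform unit vector in $L^\perp$. When $r=\dim H^\perp$ this is $\sigma_H$.

We treat two settings together. In both, put
$$\delta(k)=\varepsilon k/\sqrt n+\sqrt{k/n}.$$

* **Setting I.** $\sigma_H^+=\sigma_H$, $\ \sigma_H^-=\sigma_{H^\perp}$, $\ \varepsilon=1/2$, and $\Delta=\delta^2$. Thus $\Delta(k)\asymp k^2/n$.
* **Setting II.** $n$ is even, $1\le r\le n/2$, $\ \sigma_H^+=\sigma_{H,r}$, $\ \sigma_H^-=\sigma_{H^\perp,r}$, $\ \varepsilon=r/n$, and $\Delta=\delta$.

Write $R_\pm g(H)=\int g\,d\sigma_H^\pm$. By invariance, $\mathbb E R_\pm g=\int g\,d\sigma$.

**Theorem 3.** Let $k\ge1$ and $\sigma(A)\ge e^{-k}$. Let $\mathcal E$ be a set of subspaces with $\mathbb P(\mathcal E)\ge e^{-k}$. In either setting,
$$\mathbb E\Big[\sqrt{\sigma_H^+(A)\,\sigma_H^-(A)}\ \Big|\ \mathcal E\Big]\ge(1-C\Delta(k))\,\sigma(A).$$

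Theorem 1 follows by taking $\mathcal E$ to be its exceptional event.

**Proof of Theorem 2.** *Upper bound.* We use Raz's random code. The players share $2^M$ standard Gaussian vectors, and Alice names the one, $g$, that maximizes $\langle g,x\rangle$.

Then $g=\xi x+g'$, where $g'$ is standard Gaussian in $x^\perp$ and independent of $\xi$. We have $\mathbb E\xi^2\asymp M$, and the Poincaré inequality gives $\operatorname{Var}\xi^2\le4\mathbb E\xi^2$. For $M\ge C$, Bob's estimator $(|P_Hg|^2-q)/(\mathbb E\xi^2-1)$ is therefore unbiased with variance $O(1/M+q/M^2)$. Apply Chebyshev's inequality.

*Lower bound $1/\alpha^2$.* By [CR], distinguishing $\langle x,u\rangle\ge2/\sqrt D$ from $\langle x,u\rangle\le-2/\sqrt D$ for unit vectors in $\mathbb R^D$ takes $\Omega(D)$ bits. Take $D=\lfloor1/(2\alpha^2)\rfloor$. Give Alice $(x,1)/\sqrt2$, and give Bob the span of $(u,1)$ and $q-1$ unused coordinate vectors. The quantity to be estimated is $(1+\langle x,u\rangle)^2/4$, and accuracy $\alpha$ separates the two cases.

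*Lower bound $\sqrt q/\alpha$.* We may assume $q\ge\alpha^{-2}$ and, by restricting the inputs, $n=2q$. Use Setting II with $r=\min(\lceil22\alpha n\rceil,n/2)$. Let $\mu_\pm$ be the law of $(x,H)$ with $x\sim\sigma_H^\pm$, and let $\mu_0$ be the product law.

Under $\mu_+$, the variable $|P_Hx|^2$ has mean $n/(2n-2r)$ and variance at most $1/n$. It equals $1$ if $r=n/2$. Hence it exceeds $1/2+\alpha$ with probability at least $0.99$. The symmetric statement holds under $\mu_-$.

Fixing the coins of an $M$-bit protocol therefore gives a partition into at most $2^{M+1}$ rectangles $Q$ on which $\mu_+$ and $\mu_-$ have total variation distance at least $0.3$. Thus
$$\sum_Q\sqrt{\mu_+(Q)\mu_-(Q)}\le\sqrt{1-0.3^2}<0.96.$$
Put $k=M+6$. The rectangles with $\mu_0(Q)\ge e^{-k}$ carry $\mu_0$-mass at least $0.99$. For each of them, Cauchy–Schwarz and Theorem 3 give
$$\sqrt{\mu_+(Q)\mu_-(Q)}\ge(1-C\delta(k))\,\mu_0(Q).$$
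So $\delta(k)\ge c$, which gives $k\ge c\min(\sqrt n/\alpha,n)=c\sqrt n/\alpha$. ∎

The rest of the paper proves Theorem 3.

## 3. Quantization by a line

A **$k$-cell** is a probability density $g\le e^k$ with respect to $\sigma$ for which there are a unit vector $v$ and an interval $I$ such that:

* $I\subset[-\sqrt{k/n},\sqrt{k/n}]$ and $|I|\le4/\sqrt n$;
* $g(x)=0$ unless $\langle x,v\rangle\in I$;
* $\int e^{\sqrt n\langle z,x\rangle}g\,d\sigma\le2e^{|z|^2}$ for all $z\perp v$.

A $k$-cell is also a $\kappa$-cell for every $\kappa\ge k$.

**Lemma 4.** Every set $D$ with $\sigma(D)\ge e^{-k}$, $k\ge1$, carries a $25k$-cell.

*Proof.* Let $X=\sqrt n\,x$ with $x$ uniform on $D$. Then $\Lambda(z)=\log\mathbb Ee^{\langle z,X\rangle}\le k+|z|^2/2$. Let $z_0$ maximize $\Lambda(z)-|z|^2$. Since $\Lambda(z_0)\ge|z_0|^2$, we have $|z_0|^2\le2k$.

Under the law tilted by $e^{\langle z_0,X\rangle-\Lambda(z_0)}$, maximality gives
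$$\mathbb Ee^{\langle z,X-2z_0\rangle}\le e^{|z|^2}\qquad\text{for all }z.$$
In particular the mean is $2z_0$, and every directional variance is at most $2$.

Choose a unit $v$ with $z_0=|z_0|v$. Condition the tilted law on $\big|\langle X,v\rangle-2|z_0|\big|\le2$, an event of probability at least $1/2$. The resulting density is at most $2e^{k+|z_0|^2+2|z_0|}\le e^{25k}$. On its support, $|\langle X,v\rangle|\le5\sqrt k$. The last condition follows from the displayed bound. ∎

**Proposition 5.** If $g$ is a $k$-cell and $k\ge8$, then
$$\mathbb P\big(\sqrt{R_+g\,R_-g}\ge1-C\Delta(k)\big)\ge1-e^{-k}.$$

**Proof of Theorem 3 from Proposition 5.** Since $\Delta(uk)\le u^2\Delta(k)$ for $u\ge1$, integrating tails gives the following fact.

> $(*)$ If $\mathbb P(Y>C\Delta(\kappa))\le e^{-\kappa}$ for all $\kappa\ge k$, then the conditional mean of $Y$ on any event of probability at least $e^{-k}$ is at most $C'\Delta(k)$.

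Let $\lambda(H)$ be bounded above and bounded away from zero. Since $\mathbb ER_\pm g=\int g\,d\sigma$, there is a bounded function $\Phi$ such that, for all bounded $g$,
$$\int\Phi g\,d\sigma=\tfrac12\,\mathbb E\big[\lambda R_+g+\lambda^{-1}R_-g\mid\mathcal E\big].$$
Let $\kappa\ge k$. By the AM–GM inequality, Proposition 5 and $(*)$, every $25\kappa$-cell satisfies $\int\Phi g\,d\sigma\ge1-C_1\Delta(\kappa)$. Lemma 4 then forces
$$\sigma\{\Phi<1-C_1\Delta(\kappa)\}<e^{-\kappa}.$$
Applying $(*)$ on the sphere gives $\int_A\Phi\,d\sigma\ge(1-C\Delta(k))\sigma(A)$.

Finally, take $\lambda^2=(\sigma_H^-(A)+\tau)/(\sigma_H^+(A)+\tau)$ and let $\tau\downarrow0$. ∎

## 4. A level-$d$ inequality for sub-Gaussian measures

Let $G$ be standard Gaussian in $\mathbb R^N$, with law $\gamma$. For tensors, $\|\cdot\|$ is the Hilbert–Schmidt norm, and $T[V]$ is the contraction of $V$ with the first slots of $T$. The notation $\|\cdot\|_p$ always means an $L^p$ norm.

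The Hermite tensors are $\mathrm{He}_d(x)=\mathbb E(x+\mathrm iG)^{\otimes d}$, with generating function $e^{\langle z,x\rangle-|z|^2/2}$. We use three standard facts [J].

* For symmetric $U$, $\|\langle U,\mathrm{He}_d(G)\rangle\|_2^2=d!\,\|U\|^2$. Different degrees are orthogonal.
* If $U$ is symmetric and traceless, then $U[\mathrm{He}_m(x)]=U[x^{\otimes m}]$.
* A polynomial $F$ of degree at most $d$ satisfies $\|F(G)\|_p\le p^{d/2}\|F(G)\|_2$ for $p\ge2$.

Call $X$ **$k$-bounded** if it has a density $f$ with respect to $\gamma$ and $\|f\|_{L^2(\gamma)}\le e^k$. Hölder's inequality and interpolation give
$$\mathbb E|F(X)|\le e^{2k/p}\|F(G)\|_p\qquad(p\ge2).\tag{1}$$
Call $X$ **sub-Gaussian** if $\|\langle X,\theta\rangle\|_p\le K\sqrt p$ for all unit $\theta$ and all $p\ge1$. Constants below may depend on $K$, which is absolute in every application.

**Lemma 6.** Let $X,X'$ be $k$-bounded, with $X$ sub-Gaussian. Let $1\le d=m+l\le k$ and $T=\mathbb E\,\mathrm{He}_d(X)$. Then
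$$\mathbb E\,\|T[\mathrm{He}_m(X')]\|\le C^d(kd)^{m/2+l/4}.$$

For $m=0$ the bound is $C^d(kd)^{d/4}$. The usual level-$d$ inequality gives only $C^dk^{d/2}$.

*Proof.* **Step 1: a coupling.** Let $f$ be the density of $X'$. Föllmer's construction [F, Le] gives a Brownian motion $(G_t)$ and an adapted drift $(u_t)$ with the following properties. If $G=G_1$ and $S=\int_0^1u_t\,dt$, then $G+S$ has the law of $X'$, and
$$\log f(G+S)=M+V/2,\qquad M=\int_0^1\langle u_t,dG_t\rangle,\quad V=\int_0^1|u_t|^2dt.$$
We take $X'=G+S$. Since $\mathbb Ee^{-M/2-V/8}\le1$, Cauchy–Schwarz gives
$$\mathbb Ee^{V/16}\le\big(\mathbb Ef(X')^{1/2}\big)^{1/2}\le e^{k/2}.$$
As $|S|^2\le V$, it follows that
$$\mathbb E|S|^{2j}\le(Ck)^j\qquad(j\le k).\tag{2}$$

Choose a symmetric unit tensor $U=U(X')$ of order $l$ that norms $T[\mathrm{He}_m(X')]$. Expanding $\mathrm{He}_m(G+S)$ gives
$$\mathbb E\|T[\mathrm{He}_m(X')]\|=\sum_{i+j=m}\binom mi\,\mathbb E\big\langle T,\mathrm{He}_i(G)\otimes S^{\otimes j}\otimes U\big\rangle.\tag{3}$$

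**Step 2: splitting $X$.** Take $X$, a standard Gaussian $G'$, and $(G,S)$ independent. Put $Z_1=(X+G')/\sqrt2$ and $Z=(X-G')/\sqrt2$. The pair $(Z_1,Z)$ is $k$-bounded in $\mathbb R^{2N}$, and $Z$ is $k$-bounded and sub-Gaussian. The generating function gives
$$T=2^{d/2}\,\mathbb E\big[\mathrm{He}_i(Z_1)\otimes\mathrm{He}_{j+l}(Z)\big].$$

Let $D(Z)=\mathbb E[\mathrm{He}_i(Z_1)\mid Z]$, and let $\hat D(Z)$ be a unit tensor that norms it. Apply Jensen's inequality, then (1) with $p=2k/d$, then hypercontractivity in the first variable:
$$\mathbb E\|D(Z)\|^2\le\mathbb E\langle\hat D(Z),\mathrm{He}_i(Z_1)\rangle^2\le e^d(4k/d)^i\,i!\le e^d(4k)^i.$$

Put $\Psi=\langle\mathrm{He}_{j+l}(Z),S^{\otimes j}\otimes U\rangle$. The expectation in the $(i,j)$ term of (3) equals
$$2^{d/2}\,\mathbb E_Z\big\langle D(Z),\,\mathbb E_{G,S}[\mathrm{He}_i(G)\Psi]\big\rangle.$$
Bessel's inequality gives $\|\mathbb E_{G,S}[\mathrm{He}_i(G)\Psi]\|^2\le i!\,\mathbb E_{G,S}\Psi^2$. So this expectation is at most $C^d(kd)^{i/2}\|\Psi\|_2$. It remains to prove
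$$\|\Psi\|_2\le C^d(kd)^{j/2+l/4}.\tag{4}$$

**Step 3: the case $l=0$.** For a unit vector $\theta$, the one-dimensional Hermite polynomials satisfy
$$\|\mathrm{He}_h(\langle Z,\theta\rangle)\|_4\le(Cd)^{h/2}\qquad(h\le d).\tag{5}$$
This follows from their definition, because $Z$ is sub-Gaussian.

Write $S=|S|\theta$. If $l=0$, then $|\Psi|=|S|^j\,|\mathrm{He}_j(\langle Z,\theta\rangle)|$, so (2) and (5) give (4). This proves the lemma for $l=0$. Taking $X'$ with the law of $X$, we obtain
$$\|T\|^2=\mathbb E\langle T,\mathrm{He}_d(X')\rangle\le C^d(kd)^{d/2}.\tag{6}$$

**Step 4: general $l$.** Apply (6) to $Z$, with $4k$ in place of $k$. For $1\le h\le4l$,
$$\|\mathbb E\,\mathrm{He}_h(Z)\|/\sqrt{h!}\le C^h(k/h)^{h/4}\le C^d(k/d)^l,$$
where we used $(d/h)^h\le e^d$. Let $F$ be a polynomial of degree at most $l$. Expanding $F^4$ in Hermite polynomials gives $\mathbb EF(Z)^4\le C^d(k/d)^l\|F(G)^4\|_2$. By hypercontractivity,
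$$\|F(Z)\|_4\le C^d(k/d)^{l/4}\|F(G)\|_2.\tag{7}$$

Fix $S=|S|\theta$ and $U$. Write
$$\langle U,z^{\otimes l}\rangle=\sum_{h=0}^l\langle z,\theta\rangle^h\langle U_h,z^{\otimes(l-h)}\rangle,$$
where $U_h$ is a symmetric tensor on $\theta^\perp$ with $\|U_h\|\le\binom lh$. Then
$$\Psi=|S|^j\sum_{h=0}^l\mathrm{He}_{j+h}(\langle Z,\theta\rangle)\,\langle U_h,\mathrm{He}_{l-h}(Z)\rangle.$$
By (5) and (7), its $L^2$ norm in $Z$ is at most $C^d|S|^jd^{(j+l)/2}(k/d)^{l/4}$. Now (2) gives (4). ∎

### Transfer to the sphere

Call a probability density $f_*$ on $S^{N-1}$ **$k$-regular** if $f_*\le e^k$ and $\sqrt N\,y$ is sub-Gaussian for $y\sim f_*$. Write $f_d$ for the degree-$d$ spherical harmonic component of a function $f$.

**Lemma 7.** Suppose $|f|\le f_*$ with $f_*$ $k$-regular, and $1\le d=m+l\le k\le N$. Write $f_d(y)=\langle\Theta,y^{\otimes d}\rangle$ with $\Theta$ symmetric and traceless. For $w$ uniform on $S^{N-1}$ and $p=2k/d$,
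$$\big\|\,\|\Theta[w^{\otimes m}]\|\,\big\|_p\le C^d(k/d)^{m/2}(N^2k/d^3)^{l/4}.$$

*Proof.* Since $f=(2f_*+f)-2f_*$, we may assume that $f$ is a probability density bounded by $3f_*$.

Let $y\sim f$. Let $R$ be an independent $\chi$ variable with $N+h$ degrees of freedom, where $h=\max(d-2,0)$. Then $X=Ry$ has density $|x|^hf(x/|x|)/\mathbb E|G|^h$ with respect to $\gamma$, so it is $Ck$-bounded. It is sub-Gaussian because, for all $u\ge1$,
$$\|R\|_u\le C\sqrt{N+u},\qquad\|\langle y,\theta\rangle\|_u\le\min(1,C\sqrt{u/N}).$$

This choice of $R$ makes $T=\mathbb E\,\mathrm{He}_d(X)$ traceless. Indeed, for $d\ge2$, taking the Laplacian in $z$ of the generating function gives
$$\operatorname{tr}\mathrm{He}_d=\big(|x|^2-(N+d-2)-x\cdot\nabla\big)\mathrm{He}_{d-2}.$$
Integration by parts gives $\mathbb E[(R^2-(N+d-2))\phi(R)-R\phi'(R)]=0$ for every polynomial $\phi$, so the trace has mean zero.

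For symmetric traceless $U$,
$$\langle T,U\rangle=\mathbb ER^d\int\langle U,y^{\otimes d}\rangle f_d\,d\sigma=\frac{d!\,\mathbb ER^d}{\mathbb E|G|^{2d}}\,\langle\Theta,U\rangle.$$
So $\Theta$ is $T$ times a positive scalar of size at most $C^dN^{d/2}d^{-d}$.

Let $\kappa\ge k$, and let $w'$ be uniform on a set of measure at least $e^{-\kappa}$. Apply Lemma 6 with parameter $C\kappa$ and $X'=|G|w'$, where $G$ is independent of $w'$. Since $T[\mathrm{He}_m(X')]=|G|^mT[w'^{\otimes m}]$, we get
$$\mathbb E\|\Theta[w'^{\otimes m}]\|\le\beta\,(\kappa/k)^{d/2},\qquad\beta=C^d(k/d)^{m/2}(N^2k/d^3)^{l/4}.$$
Hence $\mathbb P\big(\|\Theta[w^{\otimes m}]\|>\beta(\kappa/k)^{d/2}\big)\le e^{-\kappa}$. Therefore
$$\mathbb E\big(\|\Theta[w^{\otimes m}]\|/\beta\big)^p\le1+\int_k^\infty(\kappa/k)^ke^{-\kappa}\,d\kappa\le2.\qquad∎$$

## 5. Averages over orbits

From now on $N=n-1$. A **frame** $\omega=(w,E_1,E_2)$ is an orthogonal decomposition $\mathbb R^N=\mathbb Rw\oplus E_1\oplus E_2$, with $|w|=1$ and fixed dimensions $q_1,q_2\ge n/3$. Let $P_i$ be the projection onto $E_i$. For $y\in S^{N-1}$ put
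$$t=\langle y,w\rangle,\qquad\rho_i=|P_iy|,\qquad b=n\big(\rho_1^2/q_1-\rho_2^2/q_2\big).$$

**Lemma 8.** Let $1\le d\le k\le n/6$. The average of $f_d$ over the $O(E_1)\times O(E_2)$-orbit of $y$ has the form
$$\sum_{m+2j=d}c_{m,j}(t,\rho_1,\rho_2)\,Y_{m,j}(f,\omega).$$
Here $Y_{m,j}$ is linear in $f$, the coefficients do not depend on $f$, and the following hold.

1. $c_{1,0}=\sqrt k\,t$ and $c_{0,1}=kb/\sqrt{2n}$. In general,
$$|c_{m,j}|\le C^d\Big(\big(|t|+\sqrt{d/n}\big)\sqrt{k/d}\Big)^m\Big(\big(|b|+\sqrt{d/n}\big)\frac k{\sqrt{nd}}\Big)^j.$$
2. If $|f|$ is bounded by a $k$-regular density and $\omega$ is uniform, then $\|Y_{m,j}(f,\omega)\|_{2k/d}\le C^d$.

*Proof.* **The expansion.** For $z\perp w$, separation of variables for harmonic polynomials gives
$$\langle\Theta,(tw+z)^{\otimes d}\rangle=\sum_{m+l=d}\binom dm\,p_{m,l}(t,|z|)\,\langle\Gamma_l,z^{\otimes l}\rangle.$$
Here $\Gamma_l$ is symmetric and traceless on $w^\perp$. The factor $p_{m,l}(t,\rho)=\mathbb E(t+\mathrm i\rho\zeta)^m$ is the monic homogeneous Gegenbauer polynomial, where $\zeta$ is one coordinate of a uniform unit vector in $\mathbb R^{n-2+2l}$. For $\rho\le1$,
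$$|p_{m,l}|\le\big(|t|+C\sqrt{d/n}\big)^m.$$
Comparing coefficients of $t^m$ shows that $\Gamma_l$ is the traceless part of the restriction of $\Theta[w^{\otimes m}]$ to $w^\perp$. Thus $\|\Gamma_l\|\le\|\Theta[w^{\otimes m}]\|$.

Terms with odd $l$ average to zero. Let $l=2j$ and $\Gamma=\Gamma_l$, and put $[q]_i=q(q+2)\cdots(q+2i-2)$. A uniform unit vector in $E_1$ has $2i$-th moment tensor $(2i-1)!!\operatorname{sym}(P_1^{\otimes i})/[q_1]_i$, and similarly for $E_2$. Since $\Gamma$ is traceless, $P_2$ may be replaced by $-P_1$ in contractions with $\Gamma$. The orbit average of $\langle\Gamma,z^{\otimes2j}\rangle$ is therefore $(2j-1)!!\,J_j\,\langle\Gamma,P_1^{\otimes j}\rangle$, where
$$J_j=\sum_{i=0}^j\binom ji\frac{\rho_1^{2i}\,(-\rho_2^2)^{j-i}}{[q_1]_i\,[q_2]_{j-i}}.$$
With $\beta_{m,j}=(k/d)^{m/2}(k\sqrt{n/d})^j$, define
$$c_{m,j}=\beta_{m,j}\,p_{m,2j}\,J_j,\qquad Y_{m,j}=\beta_{m,j}^{-1}\binom dm(2j-1)!!\,\langle\Gamma,P_1^{\otimes j}\rangle.$$

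**Proof of 1.** Define a linear functional on polynomials in $\xi_1,\xi_2$ by
$$\mathcal L(\xi_1^i\xi_2^h)=\frac{q_1^i\,q_2^h}{[q_1]_i\,[q_2]_h}.$$
Then
$$J_j=\mathcal L\Big[\Big(\frac bn-\frac{\rho_1^2}{q_1}(1-\xi_1)+\frac{\rho_2^2}{q_2}(1-\xi_2)\Big)^j\Big].$$
Checking on monomials gives $\mathcal L[\xi_1^2\phi'(\xi_1)]=\frac{q_1}2\mathcal L[(1-\xi_1)\phi(\xi_1)]$. So the numbers $\nu_i=\mathcal L[(1-\xi_1)^i]$ satisfy
$$\nu_0=1,\qquad\nu_1=0,\qquad(q_1/2+i)\,\nu_{i+1}=2i\,\nu_i-i\,\nu_{i-1}.$$
By induction, $|\nu_i|\le(3\sqrt{2d/q_1})^i$ for $i\le d$. The same holds for $\xi_2$, and $\mathcal L$ factors over the two variables. Hence $|J_j|\le\big((|b|+C\sqrt{d/n})/n\big)^j$, which proves 1.

**Proof of 2.** Fix $w$, and let $p=2k/d$, so that $pj\le k$. Let $\Xi$ be a matrix whose $q_1$ columns are independent standard Gaussians in $w^\perp$, and take $E_1$ to be its range. Polar decomposition gives $\mathbb E[\,|\Xi^Tz|^{2j}\mid E_1]=[n-2]_j\,|P_1z|^{2j}$. By linearity,
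$$\mathbb E\big[\langle\Gamma,(\Xi\Xi^T)^{\otimes j}\rangle\mid E_1\big]=[n-2]_j\,\langle\Gamma,P_1^{\otimes j}\rangle.$$

Let $\Xi'$ be an independent copy of $\Xi$, and put $M_\pm=\Xi\pm\Xi'$. The matrices $M_+$ and $M_-$ are independent. Every Wick pairing of two entries of $\Xi'$ takes a trace of $\Gamma$, so
$$\langle\Gamma,(\Xi\Xi^T)^{\otimes j}\rangle=\mathbb E_{\Xi'}\langle\Gamma,(M_+M_-^T)^{\otimes j}\rangle.$$
Given $M_-$, the last integrand is a homogeneous polynomial of degree $j$ in $M_+$. Its coefficient tensor is traceless and has norm at most $\|M_-\|_{\rm op}^j\|\Gamma\|$. Its $L^p$ norm is thus at most $(2pj)^{j/2}\|M_-\|_{\rm op}^j\|\Gamma\|$.

The $L^k$ norm of $\|M_-\|_{\rm op}$ is at most $C\sqrt n$. By Jensen's inequality,
$$\|\langle\Gamma,P_1^{\otimes j}\rangle\|_p\le(Ck/n)^{j/2}\|\Gamma\|.$$
Now integrate over $w$ using Lemma 7:
$$\beta_{m,j}\|Y_{m,j}\|_p\le C^dd^j(k/n)^{j/2}(k/d)^{m/2}(n^2k/d^3)^{j/2}=C^d\beta_{m,j}.\qquad∎$$

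## 6. The chordal distance to the codeword

Fix a $k$-cell $g$ with $k\ge8$, axis $v$ and interval $I$. In proving Proposition 5 we may assume that $\delta=\delta(k)$ is below a small absolute constant. Then $k/n$ is small and $n$ is large.

Let $q=\dim H$. The squared chordal distance from $\mathbb Rv$ to $H$ is
$$s=|P_{H^\perp}v|^2\sim\mathrm{Beta}\big(\tfrac{n-q}2,\tfrac q2\big).$$
Its distribution function is the volume of a chordal ball of unequal dimensions in the sense of [DRL]. The variable $\sqrt n\,(s-\frac12)$ is sub-Gaussian. Call $s$ **good** if $|s-\frac12|\le C\sqrt{k/n}$, with $C$ chosen so that this fails with probability at most $e^{-2k}$. Good values lie in $[\frac14,\frac34]$.

Define a frame in $v^\perp\cong\mathbb R^N$ by
$$P_Hv=(1-s)v+\sqrt{s(1-s)}\,w,\qquad E_1=H\cap v^\perp,\qquad E_2=H^\perp\cap v^\perp.$$
By invariance, this frame is uniform and independent of $s$.

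Write $x=av+\sqrt{1-a^2}\,y$ with $y\in S^{N-1}$. Under $\sigma$, the variable $y$ is uniform and independent of $a$, whose law we call $\pi$. Under $\sigma_H^\pm$, let $W_a^\pm(s)$ be the density of $a$ with respect to $\pi$, and let $\mu^\pm_{H,a}$ be the conditional law of $y$. This law is invariant under $O(E_1)\times O(E_2)$. With $g_a(y)=g(x)$,
$$R_\pm g(H)=\int_IW_a^\pm(s)\int g_a\,d\mu_{H,a}^\pm\;d\pi(a).\tag{8}$$

**Lemma 9.** For good $s$, almost all $a,a'\in I$, and $1\le d\le k$:

(a) $W_a^\pm/W_{a'}^\pm=1+O(\delta)$.

(b) $W_a^+W_a^-\ge1-C\Delta(k)$.

(c) Under $\mu_{H,a}^\pm$,
$$\|t\|_{2d}\le C\big(\varepsilon\sqrt{k/n}+\sqrt{d/n}\big),\qquad\|b\|_{2d}\le C\big(\varepsilon+\sqrt{d/n}\big).$$
Two independent samples satisfy $\|\langle y,y'\rangle\|_k\le C\sqrt{k/n}$.

(d) In Setting I, $t$ and $b$ take constant values $t_\pm,b_\pm$ under $\mu^\pm_{H,a}$, and $|t_++t_-|+|b_++b_-|\le Ck/n$.

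*Proof.* Interchanging $H$ and $H^\perp$ sends $(s,t,b)$ to $(1-s,-t,-b)$, so we compute for the plus sign. In both settings $r=\varepsilon n+O(1)$.

For the random subspace $L\subset H^\perp$, write $\ell=|P_Lv|^2=sB$. If $L=H^\perp$, then $B=1$. Otherwise we are in Setting II and $B\sim\mathrm{Beta}(r/2,\,n/4-r/2)$. In all cases $\mathbb EB=2\varepsilon$.

The formula for a marginal of a sphere gives $W_a^+(s)=\mathbb E\psi_a(sB)$, where
$$\psi_a(\ell)=\frac{\kappa_{n-r}}{\kappa_n}\,\frac{\big(1-a^2/(1-\ell)\big)_+^{(n-r-3)/2}}{\sqrt{1-\ell}\;(1-a^2)^{(n-3)/2}},\qquad\kappa_m=\frac{\Gamma(m/2)}{\sqrt\pi\,\Gamma((m-1)/2)}.$$
For $\ell\le3/4$ and $a\in I$, the first two $\ell$-derivatives of $\log\psi_a$ are $O(k)$, and
$$\partial_a\log\psi_a(\ell)=\frac{a\,[\,r(1-a^2)-(n-3)\ell\,]}{(1-a^2)(1-\ell-a^2)}.\tag{9}$$

**The conditional law of $B$.** Let $\mathbb E^*$ denote expectation given $H$ and $a$. It reweights the law of $B$ by $\psi_a(sB)$. We claim that for all $s\le3/4$ and $p\ge1$,
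$$\big(\mathbb E^*|B-2\varepsilon|^p\big)^{1/p}\le C\Big(\frac{\varepsilon k}n+\frac1{\sqrt n}+\frac p{k+\sqrt n}\Big).\tag{10}$$

This is trivial if $B=1$. Otherwise the gamma representation of the beta law writes $B$ as a conditional expectation of $4/n$ times a $\mathrm{Gamma}(r/2)$ variable. By Jensen's inequality,
$$\mathbb Ee^{u(B-2\varepsilon)}\le e^{-2\varepsilon u}(1-4u/n)^{-r/2}\le e^{C\varepsilon u^2/n}\qquad(|u|\le n/8).$$
Also $\mathbb E|B-2\varepsilon|\le C/\sqrt n$. Since $\log\psi_a$ is $Ck$-Lipschitz, Jensen's inequality bounds the normalized weight by $\exp(Ck|B-2\varepsilon|+Ck/\sqrt n)$. For $u=k+\sqrt n$ we conclude that
$$\mathbb E^*e^{u|B-2\varepsilon|}\le\exp\big(Cu(\varepsilon k/n+n^{-1/2})\big),$$
which implies (10).

**(a)** By (9) and (10),
$$|\partial_a\log W_a^+|\le C|a|\big(1+\varepsilon k+\varepsilon n|s-\tfrac12|+n\,\mathbb E^*|B-2\varepsilon|\big)\le C(\varepsilon k+\sqrt k)=C\delta\sqrt n.$$
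Since $|I|\le4/\sqrt n$, this proves (a).

**(b), Setting I.** Put $\eta=1-2s$. Since $\kappa_m=\sqrt{m/2\pi}\,(1+O(1/m))$, for $|\eta|\le1/2$ we have
$$\log W_a^\pm=-\tfrac12\log(1\pm\eta)\pm\frac{na^2}2\,\frac\eta{1\pm\eta}+O\Big(\frac{(1+na^2)^2}n\Big).\tag{11}$$
The terms of first order in $\eta$ cancel when we add the two signs. The sum is at least $-Ck\eta^2-Ck^2/n\ge-C'k^2/n$.

**(b), Setting II.** Write $W=W_a^+$, so that $W_a^-(s)=W(1-s)$. Use Cauchy–Schwarz, the second derivative bound, Jensen's inequality, and (10) at $s=1/2$:
$$\sqrt{W(s)W(1-s)}\ge\mathbb E\big[\psi_a(B/2)\,e^{-Ck(s-1/2)^2B^2}\big]\ge W(\tfrac12)\,e^{-C\delta^2}.$$

To bound $W(\frac12)$ from below, we use the identity $\mathbb E_sW(s)=1$. For $s\le3/4$,
$$|\partial_s\log W|\le Ck\,\mathbb E^*B\le C\delta\sqrt n.$$
Hence $\mathbb E_s[W(s)\mathbf 1_{s\le3/4}]\le(1+C\delta)W(\frac12)$.

The remaining part is $\mathbb P(s>3/4\mid\langle x,v\rangle=a)$, with $x\sim\sigma_H^+$. By invariance we may instead fix $(x,H)$ and take $v=ax+\sqrt{1-a^2}\,u$, where $u$ is a uniform unit vector in $x^\perp$. Concentration on the sphere bounds this probability by $Ce^{-cn}\le C'\delta$. Thus $W(\frac12)\ge1-C\delta$.

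**(c)** Given $L$ and $a$, we have $y=y_0+\sqrt{1-|y_0|^2}\,u$. Here $u$ is a uniform unit vector in $L^\perp\cap v^\perp$, a space of dimension at least $n/3$, and
$$y_0=-\frac{a\,(P_Lv-\ell v)}{(1-\ell)\sqrt{1-a^2}}.$$
Since $P_{H^\perp}w=-\sqrt{(1-s)/s}\;P_{H^\perp}v$, we get
$$|y_0|^2\le Ca^2B,\qquad\langle y_0,w\rangle=\frac{a\,\ell\sqrt{(1-s)/s}}{(1-\ell)\sqrt{1-a^2}}=O(|a|B).\tag{12}$$
By (10), the conditional $L^{2d}$ norm of $aB$ is at most $C(\varepsilon\sqrt{k/n}+\sqrt{d/n})$. Also $\|\langle u,\theta\rangle\|_p\le C\sqrt{p/n}$ for unit $\theta$. These give the bounds on $t$ and on $\langle y,y'\rangle$.

Next, $b=y^TQy$ with $Q=n(P_1/q_1-P_2/q_2)$. This matrix has trace zero and operator norm at most $3$. The space containing $u$ has codimension $r$ in $v^\perp$, so $|\mathbb E\,u^TQu|\le C\varepsilon$. Concentration on the sphere gives $\|u^TQu\|_{2d}\le C(\varepsilon+\sqrt{d/n})$. The terms involving $y_0$ obey the same bound, by (12).

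**(d)** In Setting I, $u\in E_1$ and $\ell=s$. Thus
$$t_+=\frac a{\sqrt{1-a^2}}\sqrt{\frac s{1-s}},\qquad t_-=-\frac a{\sqrt{1-a^2}}\sqrt{\frac{1-s}s},$$
while $b_+=n(1-t_+^2)/q_1$ and $b_-=-n(1-t_-^2)/q_2$. The claim follows because $s$ is good and $|q_1-q_2|\le1$. ∎

**Remark (sharpness of Theorem 1).** Let $\beta>0$ be a small constant, let $C\le k\le\sqrt n$, and put $A=\{x:\beta k\le n\langle x,v\rangle^2\le\beta k+1\}$. Then $\sigma(A)\ge e^{-k}$. For $|\eta|\le1/2$, (11) gives
$$\log\frac{\sigma_H(A)\sigma_{H^\perp}(A)}{\sigma(A)^2}\le-\beta k\eta^2+O(\eta^2)+O\big((1+\beta k)^2/n\big).$$
The event $ck/n\le\eta^2\le1/4$ has probability greater than $e^{-k}$. On this event the right side is at most $-c'k^2/n$.

## 7. Proof of Proposition 5

Condition on a good value of $s$, so that only the uniform frame $\omega$ is random. By the definition of a cell, the density $f_*=\int g_a\,d\pi(a)$ is $k$-regular.

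Let $\overline W^\pm$ be the mean of $W_a^\pm$ when $x$ has density $g$, and put $h_\pm(a)=W_a^\pm/\overline W^\pm$. Lemma 9(a),(b) and Cauchy–Schwarz give
$$h_\pm=1+O(\delta),\qquad\overline W^+\overline W^-\ge1-C\Delta(k).\tag{13}$$

For $1\le d=m+2j\le k$, let $c_{m,j}^\pm(a)=\int c_{m,j}\,d\mu_{H,a}^\pm$. By invariance this does not depend on $\omega$. Lemma 8(1), Lemma 9(c) and Cauchy–Schwarz give
$$|c_{m,j}^\pm(a)|\le C^d\Big(\frac{\varepsilon k}{\sqrt{nd}}+\sqrt{\frac kn}\Big)^m\Big(\frac{\varepsilon k}{\sqrt{nd}}+\frac kn\Big)^j\le C^d\delta^{m+j}.$$
Define $f_{m,j}^\pm=\int h_\pm(a)\,c_{m,j}^\pm(a)\,g_a\,d\pi(a)$. These functions do not depend on $\omega$, and
$$|f_{m,j}^\pm|\le C^d\delta^{m+j}f_*.\tag{14}$$
Expanding each $g_a$ in spherical harmonics in (8), we obtain
$$\frac{R_\pm g}{\overline W^\pm}=1+z_\pm,\qquad z_\pm=\sum_{1\le m+2j\le k}Y_{m,j}(f_{m,j}^\pm,\omega)+e_\pm,$$
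where $e_\pm$ is the contribution of the degrees above $k$.

**High degrees.** For fixed $a$, the map $f\mapsto\int f\,d\mu_{H,a}^\pm$ is an $O(N)$-equivariant contraction from $L^2(S^{N-1})$ to $L^2(\omega)$. By Schur's lemma, it sends different degrees to orthogonal subspaces and is a multiple of an isometry on each degree.

By the addition formula, its squared norm on degree $d$ is $\mathbb E\,\mathcal P_d(\langle y,y'\rangle)$, where $y,y'$ are independent samples of $\mu^\pm_{H,a}$. Here
$$\mathcal P_d(\tau)=\mathbb E\big(\tau+\mathrm i\sqrt{1-\tau^2}\,\zeta\big)^d$$
is the normalized Gegenbauer polynomial, and $\zeta$ is one coordinate of a uniform point of $S^{N-2}$.

For $d>k$ we have $|\mathcal P_d(\tau)|\le\mathbb E(\tau^2+\zeta^2)^{k/2}$. By Lemma 9(c), the squared norm is at most $(Ck/n)^{k/2}$. Since $g_a\le e^k$, $k\ge8$, and $k/n\le\delta^2$ is small,
$$\|e_\pm\|_2\le Ce^k(Ck/n)^{k/4}\le e^{-2k}\delta^2.$$
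So for each sign, $|e_\pm|\le\delta^2$ except with probability $e^{-4k}$.

**Low degrees.** Use (14), Lemma 8(2), and Markov's inequality in $L^{2k/d}$ at $e^{2d}$ times the norm. Each of the bounds
$$|Y_{m,j}(f_{m,j}^\pm,\omega)|\le C^{m+2j}\delta^{m+j}$$
fails with probability at most $e^{-4k}$. When all of them hold, the terms with $m+j=1$ are $O(\delta)$, and those with $m+j\ge2$ sum to $O(\delta^2)$. Thus $|z_\pm|\le C\delta$.

**Cancellation in Setting I.** By Lemma 8(1) and Lemma 9(d), both $c_{1,0}^++c_{1,0}^-$ and $c_{0,1}^++c_{0,1}^-$ are $O(\delta^2)$. Together with (13), this gives
$$|f_{m,j}^++f_{m,j}^-|\le C\delta^2f_*\qquad(m+j=1).$$
Apply Lemma 8(2) and Markov's inequality to these two sums. Outside two further events of probability at most $e^{-4k}$ each, $|z_++z_-|\le C\delta^2$.

**Conclusion.** In both settings we have shown that $(1+z_+)(1+z_-)\ge1-C\Delta(k)$. By (13),
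$$R_+g\,R_-g\ge1-C'\Delta(k).$$
The total failure probability, including the event that $s$ is not good, is at most
$$e^{-2k}+(2k^2+4)e^{-4k}\le e^{-k}.$$
This proves Proposition 5, and with it Theorems 3, 1 and 2. ∎
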